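\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\newtheorem{claim}{Claim}
\newtheorem{ques}{Question}

\newcommand{\Teich}{\mathrm{Teich}}
\newcommand{\PMF}{\mathbb{P}\mathcal{MF}}
\newcommand{\MCG}{\mathcal{MCG}}
\newcommand{\calC}{\mathcal C}
\newcommand{\calF}{\mathcal F}
\newcommand{\calG}{\mathcal G}
\newcommand{\calK}{\mathcal K}
\newcommand{\calQ}{\mathcal Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\epsilon}

\title{Generic directions in Teichm\"uller space and their dimension}
\author{Claude}
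\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the Teichm\"uller rays tracked by typical sample paths of a random walk on the mapping class group, answering a question of Durham--Wu--Zhu. We then prove that the harmonic measure on Thurston's boundary is exact dimensional, and that it has full dimension only when it lies in the Lebesgue class. In particular, the generic directions of a finitely supported walk form a set of positive Hausdorff codimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\ge2$. A random walk on the mapping class group $G=\MCG(S)$ selects a random direction in the Teichm\"uller space $\Teich(S)$. Kaimanovich--Masur \cite{KM} proved that sample paths converge to uniquely ergodic points of Thurston's boundary $\PMF(S)$, and Tiozzo \cite{Tio} proved that they stay sublinearly close to Teichm\"uller rays. These rays are sublinearly Morse, by Gekhtman--Qing--Rafi \cite{GQR}. That property does not single them out: Durham--Wu--Zhu \cite{DWZ} found sublinearly Morse rays which are not uniquely ergodic. They asked the following.

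\begin{ques}\label{q:main}
Do the rays tracked by sample paths admit a complete description in terms of the geometry of $\Teich(S)$ itself?
\end{ques}

We give such a description, and then measure the set that it describes.

Fix $o\in\Teich(S)$ and put $|a|=d(o,ao)$ for $a\in G$. Throughout, $\mu$ is a probability measure on $G$ whose support generates $G$ as a semigroup and which has finite first moment, $\sum\mu(a)|a|<\infty$. The walk is $w_n=s_1\cdots s_n$, with independent steps of law $\mu$. We write $\ell>0$ for its drift in the Teichm\"uller metric, $h$ for its asymptotic entropy, and $\nu$ for its hitting measure on $\PMF(S)$.

Each single ray has probability zero, so Question \ref{q:main} needs a notion of typicality for a single path. We use the one familiar from normal numbers.

\begin{defin}
A sequence $(s_n)_{n\geq1}$ in $G$ is \emph{normal} if each finite word $(a_1,\dots,a_k)$ occurs in it with limiting frequency $\mu(a_1)\cdots\mu(a_k)$, and $\frac1n\sum_{j\le n}|s_j|\to\sum\mu(a)|a|$. It \emph{tracks} a ray $\gamma$ if $d(w_no,\gamma(\ell n))=o(n)$. A ray is \emph{$\mu$-generic} if some normal sequence tracks it.
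\end{defin}

Almost every sequence of steps is normal and tracks a ray. The definition allows a zero density of steps outside $\supp\mu$. This is irrelevant when $\mu$ has full support, and we remove it below when $\mu$ has finite support.

Let $\calQ$ be the moduli space of unit area quadratic differentials. A ray \emph{equidistributes} to a measure $m$ on $\calQ$ if time averages of bounded continuous functions along it converge to their $m$-integrals.

\begin{thm}\label{thm:char}
There is an ergodic probability measure $m_\mu$ for the Teichm\"uller flow on $\calQ$ with the following properties.
\begin{enumerate}
\item A Teichm\"uller ray is $\mu$-generic if and only if it equidistributes to $m_\mu$.
\item If $\mu$ has finite support, a ray is tracked by a normal sequence with all its steps in $\supp\mu$ if and only if it equidistributes to $m_\mu$ and has uniformly integrable excursions.
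\end{enumerate}
\end{thm}

The last condition (Definition \ref{def:exc}) says that, on average, little length is needed to bypass the largest thin excursions of the ray inside the thick part. The dependence of the criterion on $\mu$ cannot be avoided, because one generic ray already determines the class of $\nu$.

\begin{cor}\label{cor:disjoint}
For two walks $\mu,\mu'$, either the generic rays coincide and $\nu,\nu'$ are equivalent, or no ray is generic for both and $\nu,\nu'$ are mutually singular.
\end{cor}

\begin{proof}
If $m_\mu=m_{\mu'}$, the generic rays coincide. By Proposition \ref{prop:measure}, $\nu$ and $\nu'$ then agree on $G$-invariant sets, and being quasi-invariant they are equivalent. Otherwise no ray is generic for both. Since the ray from $o$ to $\nu$-almost every point is $\mu$-generic, and likewise for $\mu'$, the measures are singular.
\end{proof}

Train track charts make $\PMF(S)$ a piecewise linear sphere of dimension $6g-7$, with a bi-Lipschitz class of metrics and a Lebesgue measure class. Let $\calG_\mu\subset\PMF(S)$ be the set of vertical foliations of all $\mu$-generic rays. Recall that $\nu$ is \emph{exact dimensional} if $\log\nu(B(\xi,r))/\log r$ converges almost everywhere, as $r\to0$, to a constant $\dim\nu$.

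\begin{thm}\label{thm:dim}
The measure $\nu$ is exact dimensional, and
\[
\frac{h}{2\ell}\ \le\ \dim\nu\ \le\ \dim_H\calG_\mu\ \le\ \frac{h}{2\ell}+3g-4 .
\]
Moreover, the following are equivalent:
\begin{enumerate}[(a)]
\item $\dim\nu=6g-7$;
\item $\dim_H\calG_\mu=6g-7$;
\item $h=(6g-6)\ell$;
\item $\nu$ is equivalent to Lebesgue measure;
\item $m_\mu$ is the Masur--Veech probability measure.
\end{enumerate}
\end{thm}

Gadre \cite{Gad} proved that $\nu$ is singular to Lebesgue measure when $\mu$ has finite support, as conjectured in \cite{KM}. Theorem \ref{thm:dim} turns singularity into a drop in dimension.

\begin{cor}\label{cor:drop}
If $\mu$ has finite support, or more generally finite first moment in a word metric, then $\dim\nu\le\dim_H\calG_\mu<6g-7$.
\end{cor}

\begin{proof}
Gadre--Maher--Tiozzo \cite{GMT} proved that $\nu$ is singular under this hypothesis. So (d) fails, and hence so does (b).
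\end{proof}

By contrast, Lebesgue almost every direction is sublinearly Morse \cite{GQR}. The choice of metric in the moment condition matters: Eskin--Rafi \cite{ER} recently realized the Lebesgue class by a walk with an exponential moment in the Teichm\"uller metric.

The dimension theory of random matrix products does not apply to $\nu$ directly, because the action of $G$ is only piecewise linear. Our main tool is a linear model for the walk.

\begin{thm}\label{thm:linear}
There are a compact convex set $P\subset\PMF(S)$ with nonempty interior in a train track chart, a probability measure $\theta$ on $G$ with finite first moment, and a $\theta$-stationary probability measure $\rho\ll\nu$ on $P$, such that:
\begin{enumerate}
\item each element of $\supp\theta$ maps $P$ into itself and acts on it by a matrix in $\mathrm{Sp}(6g-6,\RR)$;
\item these matrices generate a strongly irreducible and proximal semigroup.
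\end{enumerate}
\end{thm}

Exact dimensionality then follows from the theorem of Ledrappier--Lessa \cite{LL} on Furstenberg measures, which extends that of Rapaport \cite{Rap}. It was previously known for harmonic measures on boundaries of hyperbolic and relatively hyperbolic groups \cite{BHM11,Tan,DY}.

Several ideas in the proofs come from earlier work. The measure $m_\mu$ is the analogue of Kaimanovich's harmonic invariant measure \cite{Kai}, and Karlsson \cite{Kar} studied random products through extremal length. The regeneration scheme behind Theorem \ref{thm:linear} follows Sznitman--Zerner \cite{SZ}; see \cite{HMM} for surface groups and \cite{Gou} for the related pivotal times. The implication (c)$\Rightarrow$(d) is modeled on the hyperbolic case \cite{BHM11,GMM,GT}.

We do not compute $\dim\nu$ within the interval of Theorem \ref{thm:dim}. Theorem \ref{thm:linear} reduces that problem to one about products of symplectic matrices.

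\section{Informal discussion of the proofs}

Along a sample path, the extremal length of the limiting foliation decays at the fastest possible exponential rate, and that of every other foliation grows. Now suppose that a normal sequence tracks a ray. The vertical foliation of the ray also decays at the fastest rate. So, seen from the position of the path at most times, it must be close to the foliation predicted by the next several steps. The same holds for the horizontal foliation and the previous steps. The statistics of the steps therefore determine those of the ray. Conversely, an equidistributed ray can be cut into long pieces, nearly all of which follow typical pieces of sample paths.

For Theorem \ref{thm:linear}, fix a pseudo-Anosov class whose foliations have only three-pronged singularities. Near these two foliations the intersection number is bilinear. Hence any mapping class that begins and ends by following the axis acts linearly near the attracting foliation. At a positive proportion of times the walk follows a translate of the axis and never returns. We cut the path at suitable times of this kind into independent blocks. A finite mean for the blocks requires that each attempted cut be accepted or rejected soon enough, and we arrange this by choosing a generic cone in the curve graph.

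The image of the chart under a product of blocks of total length $t$ is convex, has volume about $e^{-(6g-6)t}$, and has width at least about $e^{-2t}$. There are about $e^{ht/\ell}$ typical products. This gives the bounds in Theorem \ref{thm:dim}.

\section{The flow measure and its generic rays}

\subsection{Setup and notation}

Put $N=6g-6$. The symbol $\asymp$ denotes equality up to a bounded factor, and $c,C$ denote positive constants which may change from line to line. Let $\phi_t=\mathrm{diag}(e^t,e^{-t})$ be the Teichm\"uller flow and $\pi$ the projection from quadratic differentials to $\Teich(S)$. We use the same letter for a differential and its image in $\calQ$. By \cite{ABEM},
\begin{equation}\label{eq:growth}
\#\{a\in G:|a|\le T\}=O(e^{NT}).
\end{equation}
In particular $\mu$ has finite entropy. Almost surely $-\frac1n\log\mu^{*n}(w_n)\to h$ \cite{KV}, and with \eqref{eq:growth} this gives $h\le N\ell$.

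Let $\|F\|_x$ be the square root of the extremal length of a measured foliation $F$ at $x\in\Teich(S)$, and let $\|F\|=\|F\|_o$. We use the standard inequalities
\begin{equation}\label{eq:ext}
\|F\|_x\le e^{d(x,y)}\|F\|_y,\qquad i(F,F')\le\|F\|_x\|F'\|_x .
\end{equation}
At $\pi\phi_tq$, the vertical and horizontal foliations of a unit area differential $q$ have norms $e^{-t}$ and $e^t$.

Let $\calF\subset\PMF(S)^2$ be the open set of pairs which jointly fill $S$. By \cite{GM}, each $(\eta,\xi)\in\calF$ is the pair of horizontal and vertical foliations of a unique flow line. Let $q(\eta,\xi)$ be the point of that line with $\|\xi\|_{\pi q}=\|\xi\|_o$. It depends continuously on the pair. The cocycle
\[
\beta(a,\xi)=\log\big(\|\xi\|_o/\|\xi\|_{ao}\big)
\]
is continuous in $\xi$ and satisfies $|\beta(a,\xi)|\le|a|$ and
\begin{equation}\label{eq:equiv}
a\,q(a^{-1}\eta,a^{-1}\xi)=\phi_{\beta(a,\xi)}\,q(\eta,\xi).
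\end{equation}

Let $\Omega=G^{\mathbb Z}$, with the measure $\PP=\mu^{\mathbb Z}$ and the shift $\sigma$. For $\omega=(s_n)$ put $w_0=1$ and $w_n=w_{n-1}s_n$ for all $n\in\mathbb Z$. We use the following facts.
\begin{itemize}
\item Almost surely $w_no$ converges, as $n\to\pm\infty$, to minimal filling uniquely ergodic foliations $\xi^\pm$. These are independent and have nonatomic laws \cite{KM}. So $(\xi^-,\xi^+)\in\calF$.
\item Almost surely the path tracks the ray from $o$ with vertical foliation $\xi^+$. The backward path does the same for $\xi^-$ \cite{Tio}.
\item Two rays with the same uniquely ergodic vertical foliation stay a bounded distance apart \cite{Mas80}.
\end{itemize}
The law of $\xi^+$ is $\nu$. The laws of $\xi^\pm$ are quasi-invariant because $\mu$ generates $G$ as a semigroup, ergodic because $\sigma$ is, and fully supported because $G$ acts minimally on $\PMF(S)$.

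\begin{lem}\label{lem:rates}
Almost surely, for every $F\in\PMF(S)$ and each sign, $\frac1n\beta(w_{\pm n},F)$ tends to $\ell$ if $F=\xi^\pm$ and to $-\ell$ otherwise.
\end{lem}

\begin{proof}
By tracking and \eqref{eq:ext}, we may replace $w_no$ by $\gamma(\ell n)$, where $\gamma$ is the ray from $o$ to $\xi^+$. Normalize $\|\xi^+\|=1$, so that $\|\xi^+\|_{\gamma(t)}=e^{-t}$. If $F\neq\xi^+$ then $i(F,\xi^+)>0$, and \eqref{eq:ext} gives $i(F,\xi^+)e^t\le\|F\|_{\gamma(t)}\le e^t\|F\|$. The other sign is the same.
\end{proof}

\subsection{The measure}

Write $q(\omega)=q(\xi^-,\xi^+)$ and $r_n=\beta(w_n,\xi^+)$. The inner integral below is oriented, since $r_1$ may be negative.

\begin{prop}\label{prop:measure}
The formula
\[
m_\mu(f)=\frac1\ell\int_\Omega\int_0^{r_1}f(\phi_tq(\omega))\,dt\,d\PP(\omega)
\]
defines an ergodic flow-invariant probability measure on $\calQ$. If $B\subset\calQ$ is a flow-invariant Borel set, then $m_\mu(B)=\PP(q(\omega)\in B)$.
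\end{prop}

\begin{proof}
Let $f$ be bounded and Borel. The inner integral is bounded by $|s_1|\sup|f|$. By \eqref{eq:equiv}, its $n$th Birkhoff sum is $\int_0^{r_n}f(\phi_tq(\omega))\,dt$. Since $r_n=\ell n+o(n)$, the time average of $f$ along the orbit of $q(\omega)$ is almost surely $m_\mu(f)$. So $m_\mu$ is positive and invariant, has mass one, and satisfies the last assertion. It is countably additive by dominated convergence. The event $\{q(\omega)\in B\}$ is $\sigma$-invariant, which gives ergodicity.
\end{proof}

Fix any $R$ large enough that $\PP\big(d(o,\pi q(\omega))<R-1\big)>0$. Let $|\cdot|_w$ be a word length on $G$.

\begin{defin}\label{def:exc}
Let $n_1<n_2<\cdots$ be the integer times at which a ray $\gamma$ is within $R$ of the orbit $Go$. Choose $a_k\in G$ with $d(a_ko,\gamma(n_k))\le R$, and let $e_k=|a_k^{-1}a_{k+1}|_w$ be the \emph{cost} of the excursion $[n_k,n_{k+1}]$. The ray has \emph{uniformly integrable excursions} if
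\[
\lim_{M\to\infty}\limsup_{T\to\infty}\frac1T\sum_{n_k\le T,\ e_k>M}e_k=0 .
\]
\end{defin}

Up to bounded additive and multiplicative errors, $e_k$ is the distance from $\gamma(n_k)$ to $\gamma(n_{k+1})$ within a thick part of $\Teich(S)$. We need the inequality
\begin{equation}\label{eq:qg}
\sum_{i\le k<j}e_k\le C\big(|a_i^{-1}a_j|_w+j-i\big).
\end{equation}
To see it, recall that $\gamma$ projects to a uniform unparameterized quasigeodesic in the curve graph of every subsurface $Y$ \cite[Theorem 6.1]{Raf}. Write $[x]_A=x$ if $x\ge A$ and $[x]_A=0$ otherwise. For large $A$ we get $\sum_{i\le k<j}[d_Y(a_k,a_{k+1})]_A\le C[d_Y(a_i,a_j)]_{A/C}$. Now sum over $Y$ and apply the Masur--Minsky distance formula \cite{MM} to both sides.

\subsection{Generic rays equidistribute}

We prove the forward implications of Theorem \ref{thm:char}. Suppose that a normal sequence tracks a ray $\gamma$ with horizontal and vertical foliations $\eta_0,\xi_0$. Extend the sequence arbitrarily to some $\omega_0\in\Omega$. Consider the homeomorphism
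\[
\hat\sigma(\omega,\eta,\xi)=(\sigma\omega,s_1^{-1}\eta,s_1^{-1}\xi)
\]
of $\Omega\times\PMF(S)^2$. Let $\lambda_n$ be the uniform measure on the first $n$ points of the orbit of $z_0=(\omega_0,\eta_0,\xi_0)$.

\begin{lem}\label{lem:graph}
The measures $\lambda_n$ converge weakly to the law $\lambda$ of $(\omega,\xi^-,\xi^+)$.
\end{lem}

\begin{proof}
By normality, the first marginals converge to $\PP$, and $|s_1|$ is uniformly integrable with respect to the $\lambda_n$. So the sequence is tight. Any limit $\lambda'$ is $\hat\sigma$-invariant with first marginal $\PP$.

The functions $b^+=\beta(s_1,\xi)$ and $b^-=\beta(s_1,\eta)$ are continuous and dominated by $|s_1|$. Their Birkhoff sums at $z_0$ are $\beta(w_n,\xi_0)$ and $\beta(w_n,\eta_0)$. By tracking and \eqref{eq:ext}, these are $\ell n+o(n)$ and $-\ell n+o(n)$. Hence $\int b^\pm d\lambda'=\pm\ell$.

By Lemma \ref{lem:rates}, the forward Birkhoff average of $b^+$ is $\ell$ where $\xi=\xi^+(\omega)$, and $-\ell$ elsewhere. So $\xi=\xi^+(\omega)$ holds $\lambda'$-almost everywhere. The backward Birkhoff sums of $b^-$ are $-\beta(w_{-n},\eta)$. Their average is $-\ell$ where $\eta=\xi^-(\omega)$, and $\ell$ elsewhere. So $\eta=\xi^-(\omega)$ almost everywhere, and $\lambda'=\lambda$.
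\end{proof}

Let $f$ be bounded and continuous on $\calQ$, and put
\[
\hat f(\omega,\eta,\xi)=\int_0^{\beta(s_1,\xi)}f(\phi_tq(\eta,\xi))\,dt .
\]
This function is continuous on the open set $\Omega\times\calF$, which has full $\lambda$-measure and contains the orbit of $z_0$. It is dominated by $|s_1|\sup|f|$. Therefore
\[
\frac1n\int_0^{\beta(w_n,\xi_0)}f(\phi_tq(\eta_0,\xi_0))\,dt=\int\hat f\,d\lambda_n\longrightarrow\int\hat f\,d\lambda=\ell\,m_\mu(f).
\]
Since $\beta(w_n,\xi_0)=\ell n+o(n)$, the ray equidistributes to $m_\mu$.

Now suppose also that all steps lie in a finite set. Call $n$ a \emph{visit} if $\hat\sigma^nz_0$ lies in the open set $V=\{d(o,\pi q(\eta,\xi))<R-1\}$. By \eqref{eq:equiv}, $w_no$ is then within $R-1$ of $\gamma(u_n)$, where $u_n$ is $\beta(w_n,\xi_0)$ plus a constant. So $\lfloor u_n\rfloor$ is one of the times $n_k$ when $n$ is a large visit.

The points whose next $M$ iterates avoid $V$ form a closed set. Its $\lambda$-measure tends to $0$ as $M\to\infty$, because $\lambda$ is ergodic and $\lambda(V)>0$. By Lemma \ref{lem:graph}, the gaps between visits of length more than $M$ therefore cover a set of integers whose upper density tends to $0$.

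All but finitely many excursions lie between $\lfloor u_n\rfloor$ and $\lfloor u_{n'}\rfloor$ for some consecutive visits $n<n'$. For excursions starting before time $T$ we can take $n'=O(T)$. By \eqref{eq:qg}, the excursions between these two times have total cost at most $C(n'-n)$. So excursions of cost more than $M$ arise only in gaps longer than $M/C$, and their total cost is at most $C$ times the total length of those gaps. Hence the excursions are uniformly integrable.

\subsection{Equidistributed rays are generic}

Enumerate the finite words in $G$. Call a word \emph{$j$-normal} if its mean step length, and the frequencies in it of the first $j$ words, are within $1/j$ of their expected values. Let $O(j,L)$ be the set of differentials $q$ for which there are a $j$-normal word $(s_1,\dots,s_n)$ in $\supp\mu$, an element $a\in G$, and times $t'\in(0,L/j)$ and $t''\in(L-L/j,L)$ such that:
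\begin{itemize}
\item $|\ell n-L|<L/j$, and $d(aw_ko,\pi\phi_{\ell k}q)<L/j$ for $0\le k\le n$;
\item $d(ao,\pi\phi_{t'}q)<R-1$ and $d(aw_no,\pi\phi_{t''}q)<R-1$.
\end{itemize}
This set is open and $G$-invariant.

Almost every $\omega$ is normal and tracks the ray of $q(\omega)$, and its visits have positive density. So for each $u\in\RR$ we have $\phi_uq(\omega)\in O(j,L)$ for all large $L$: use the steps between a fixed visit with $r_n>u$ and the last visit with $r_n<u+L$. By the formula for $m_\mu$, it follows that $m_\mu(O(j,L))\to1$ as $L\to\infty$. Choose $L_j\ge j$ so that $O_j=O(j,L_j)$ has measure greater than $1-1/j$.

Suppose that $\gamma(t)=\pi\phi_tq$ equidistributes to $m_\mu$. Since $O_j$ is open, we can choose $T_j\ge j\max(L_j,T_{j-1})$ such that, for each $T\ge T_j$, the orbit spends less than $T/j$ of the time $[0,T]$ outside $O_j$.

We select disjoint intervals, called \emph{blocks}, starting from $u=T_2$. Given $u$, let $j$ satisfy $T_j\le u<T_{j+1}$. Choose $t\ge u$ with $\phi_tq\in O_j$, within $1$ of the infimum of such times. Take $[t,t+L_j]$ as a block, and continue from $u=t+L_j$.

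Each block is short compared with its position, and there are $o(T)$ blocks before time $T$. The gap $[u,t]$ lies outside $O_j$, apart from its last unit of time, so it ends by time $2u+1$. Hence for $T\in[T_j,T_{j+1})$ the gaps in $[0,T]$ have total length at most
\[
T/j+T/(j-1)+2T_{j-1}+o(T)=o(T).
\]
Call the interval from the time $t''$ of one block to the time $t'$ of the next a \emph{link}. The links before time $T$ also have total length $o(T)$.

Each block supplies a list $a,aw_1,\dots,aw_n$. Write these lists one after another, starting from the identity. The step joining two lists has length at most $2R$ plus the length of the link. So before time $T$ the joining steps have number $o(T)$ and total length $o(T)$, and the resulting sequence is normal. The element attached to time $t$ has index $t/\ell+o(t)$ and moves $o$ to within $o(t)$ of $\gamma(t)$. Thus the sequence tracks $\gamma$. This proves (1).

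For (2), note that the integer parts of the endpoints of a link are among the times $n_k$. So the joining step has word length at most $C+\sum e_k$, summed over the excursions between them. Only $o(T)$ excursions before time $T$ are involved, so by uniform integrability these word lengths add up to $o(T)$. Since $\supp\mu$ generates $G$ as a semigroup, we can replace each joining step by a word of comparable length in $\supp\mu$. This preserves normality and tracking, and completes the proof of Theorem \ref{thm:char}. \qed

\section{Mapping classes that act linearly}

Choose a pseudo-Anosov class $\psi$ whose invariant differential has only simple zeros \cite{MS}. Its attracting and repelling foliations $F^+$ and $F^-$ are uniquely ergodic and have no saddle connections.

Triangulate this differential by saddle connections. Nearby differentials are parameterized by the real and imaginary parts $x,y\in\RR^N$ of their periods. The widths of the edges are weights on a complete train track dual to the triangulation. So $x$ is a train track coordinate for the vertical foliation near $F^+$, and likewise $y$ is one for the horizontal foliation near $F^-$. Area is a nondegenerate bilinear form in $(y,x)$. In these two charts, therefore, \emph{the intersection number is a nondegenerate bilinear pairing}. The $G$-invariant symplectic form of Thurston has constant coefficients in each chart; see \cite[Chapter 3]{PH}.

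Choose compact convex neighborhoods $P^\pm\subset\PMF(S)$ of $F^\pm$ in these charts, with $P^-\times P^+\subset\calF$. Choose smaller compact convex neighborhoods $P_1^\pm\subset\operatorname{int}P^\pm$. Define the semigroup
\[
\Sigma=\{a\in G:\ aP^+\subset P_1^+,\ a^{-1}P^-\subset P_1^-\}.
\]

\begin{lem}\label{lem:linear}
The following hold for $a,b\in\Sigma$, with uniform constants.
\begin{enumerate}
\item The class $a$ acts on the cone over $P^+$ by a symplectic matrix $A_a$, and $a^{-1}$ acts on the cone over $P^-$ by its adjoint. We have $\|A_a^{\pm1}\|\asymp e^{|a|}$ and $|ab|=|a|+|b|+O(1)$.
\item The Jacobian of $a$ on $P^+$ is $\asymp e^{-N|a|}$. The set $aP^+$ is convex and contains the ball of radius $ce^{-2|a|}$ about each point of $aP_1^+$.
\item If $aP^+$ meets $bP^+$, then $|a^{-1}b|=\big||a|-|b|\big|+O(1)$. Hence each point lies in $O(T+1)$ of the sets $aP^+$ with $|a|\le T$.
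\item The matrix $A_a$ is proximal. Its attracting line is a point $\xi_a\in aP^+$, and its repelling hyperplane is the kernel of a point $\eta_a\in a^{-1}P^-$. If $a$ is a product of $k$ elements of $\Sigma$, then $aP^+$ and $a^{-1}P^-$ have diameter $O(e^{-ck})$.
\end{enumerate}
\end{lem}

\begin{proof}
For $\eta$ in the cone over $P^-$, the function $\xi\mapsto i(\eta,a\xi)=i(a^{-1}\eta,\xi)$ is linear on the cone over $P^+$. The functionals $i(\eta,\cdot)$ span the dual space, so $a$ acts linearly. The same identity gives the statement about the adjoint. The matrix preserves Thurston's form.

Let $\xi\in P^+$. The pairs $(F^-,a\xi)$ and $(a^{-1}F^-,\xi)$ lie in the compact set $P^-\times P^+$. By \eqref{eq:equiv}, the geodesic of $q(F^-,a\xi)$ is within $O(1)$ of $o$ at time $0$, and within $O(1)$ of $ao$ at time $t=\beta(a,a\xi)$. So $|t|=|a|+O(1)$, while $e^t=\|a\xi\|/\|\xi\|$.

If $|a|$ is large, the sign of $t$ is constant on the connected set $P^+$. It cannot be negative: the cone contains a basis, so $A_a$ would have small norm, although its determinant is $1$. Thus $t=|a|+O(1)$ in all cases, and $A_a$ stretches every vector of the cone by $\asymp e^{|a|}$. A symplectic matrix and its inverse have comparable norms, so (1) follows.

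A matrix $A$ of determinant $1$ acts on projective space with Jacobian $(\|Av\|/\|v\|)^{-N}$, and the inverse map is $\|A\|\|A^{-1}\|$-Lipschitz. This gives (2).

For (3), let $\xi\in aP^+\cap bP^+$. By the above, the geodesic of $q(F^-,\xi)$ passes within $O(1)$ of $ao$ and $bo$ at times $|a|$ and $|b|$. The count follows because the action of $G$ is proper.

Finally, $a$ and $a^{-1}$ map $P^+$ and $P^-$ into fixed compact subsets of their interiors. So they contract the Hilbert metrics uniformly, and (4) is the Birkhoff--Perron--Frobenius theorem.
\end{proof}

The next lemma recognizes elements of $\Sigma$.

\begin{lem}\label{lem:align}
There are open neighborhoods $P_0^\pm\subset P_1^\pm$ of $F^\pm$ and a constant $\Lambda$ with the following property. If $a\in G$ and $x,y$ are nonzero measured foliations with
\[
[ax]\in P_0^+,\quad[a^{-1}y]\in P_0^-,\quad\|ax\|\ge\Lambda\|x\|,\quad\|a^{-1}y\|\ge\Lambda\|y\|,
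\]
then $a\in\Sigma$.
\end{lem}

\begin{proof}
Let $[\zeta]\in P^+$ with $\|\zeta\|=1$. By \eqref{eq:ext} and compactness of $P^-\times P^+$,
\[
i(a\zeta,ax)=i(\zeta,x)\le\|ax\|/\Lambda,\qquad
\|a\zeta\|\,\|y\|\ge i(\zeta,a^{-1}y)\ge c\Lambda\|y\| .
\]
So the unit multiples of $a\zeta$ and $ax$ have intersection number at most $1/(c\Lambda^2)$. The only point of $\PMF(S)$ with zero intersection with $F^+$ is $F^+$. By compactness, $[a\zeta]\in P_1^+$ if $P_0^+$ is small and $\Lambda$ is large. The argument for $a^{-1}P^-$ is symmetric.
\end{proof}

\section{Regeneration in the curve graph}

This section proves the following precise form of Theorem \ref{thm:linear}.

\begin{prop}\label{prop:regen}
There are an event $D$ of positive probability, depending on $(s_n)_{n\ge1}$, and random times $0=\tau_0<\tau_1<\cdots$, such that the following hold under $\QQ=\PP(\,\cdot\mid D)$.
\begin{enumerate}
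\item For each $k$, the sequence of steps after time $\tau_k$ is independent of $(s_1,\dots,s_{\tau_k})$ and has the same law as $(s_n)_{n\geq1}$. The blocks of steps between successive times $\tau_k$ are independent and identically distributed.
\item Almost surely $w_{\tau_1}\in\Sigma$ and $\xi^+\in P_1^+$.
\item Both $\tau_1$ and $|w_{\tau_1}|$ have finite mean.
\item If $\theta$ is the law of $w_{\tau_1}$, the matrices $A_a$ with $a\in\supp\theta$ generate a strongly irreducible semigroup.
\end{enumerate}
\end{prop}

Let $\rho$ be the law of $\xi^+$ under $\QQ$. Then $\rho\le\nu/\PP(D)$, and (1) gives $\theta*\rho=\rho$. So the proposition and Lemma \ref{lem:linear} imply Theorem \ref{thm:linear}, with $P=P^+$. We call the $\tau_k$ \emph{regeneration times}. By (1) and (2), $\xi^+\in w_{\tau_k}P_1^+$ for every $k$.

We first set up cones in the curve graph $\calC(S)$. Fix a vertex $\alpha$, and let $(\cdot|\cdot)$ be the Gromov product based there. For small $\kappa>0$ there is a metric $\varrho$ on the vertices together with the Gromov boundary, such that $\varrho(x,y)\asymp e^{-\kappa(x|y)}$ for $x\ne y$ \cite[Section 5]{Vai}.

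By Klarreich \cite{Kla}, curves converge to a minimal filling uniquely ergodic foliation in $\PMF(S)$ if and only if they converge to the corresponding point of $\partial\calC(S)$. Lemma \ref{lem:rates} and \eqref{eq:ext} give $i(w_n\alpha,\xi^\pm)\to0$ as $n\to\pm\infty$. So $w_n\alpha\to\xi^\pm$ in both senses. By Maher--Tiozzo \cite{MT}, the distance $d_{\calC}(\alpha,w_n\alpha)$ almost surely grows at least linearly in $|n|$.

Let $U^\pm(T)$ be the set of vertices $x$ with $(x|F^\pm)>T$. We use the north--south dynamics of $\psi$ in the following form: if $(\cdot|F^\mp)$ is bounded on a set, then high powers of $\psi^{\pm1}$ move that set into $U^\pm(T)$.

Choose $T_0$ so that $U^\pm(T_0)\subset P_0^\pm$. Enlarging $T_0$, Lemma \ref{lem:align} with $x=y=\alpha$ gives
\begin{equation}\label{eq:inSigma}
a\alpha\in U^+(T_0)\ \text{ and }\ a^{-1}\alpha\in U^-(T_0)\quad\Longrightarrow\quad a\in\Sigma .
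\end{equation}
Let $\calK_u$ be the set of vertices $x$ with $\varrho(x,F^+)<u$. Choose $u_0$ so small that $\calK_{2u_0}\subset U^+(T_0)$ and $(\cdot|F^-)$ is bounded on $\calK_{2u_0}$. After replacing $\psi$ by a power, we have
\[
\psi(\calK_{2u_0}\cup\{\alpha\})\subset\calK_{u_0},\qquad \psi^{-j}\alpha\in U^-(T_0)\quad\text{for all }j\ge1 .
\]

\begin{proof}[Proof of Proposition \ref{prop:regen}]
We may assume $\mu(\psi)>0$, by passing to a convolution power. This amounts to observing the walk along an arithmetic progression. It changes neither $\xi^\pm$ nor the facts just recalled.

Given $u\in(u_0,2u_0)$, put $\calK=\calK_u$ and $\hat\calK=\calK\cup\{\alpha\}$. Call a set of vertices \emph{unsplit} if it is contained in $\calK$ or disjoint from $\calK$. Define the independent events
\begin{align*}
D&=\{w_k\alpha\in\calK\text{ for all }k\ge1\},\\
E&=\{w_{-j}\alpha\in U^-(T_0)\text{ and }w_{-j}^{-1}\hat\calK\text{ is unsplit, for all }j\ge1\}.
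\end{align*}

\begin{claim}\label{claim:positive}
We can choose $u$ so that $D$ and $E$ have positive probability.
\end{claim}

\begin{proof}
Let $D_J$ be the event that $\psi^Jw_k\alpha\in\calK$ for all $k\ge0$. Since $\xi^+\ne F^-$ almost surely, $\PP(D_J)\to1$. Inserting $J$ initial steps equal to $\psi$ turns a path in $D_J$ into a path in $D$. So $\PP(D)>0$.

Let $E_J$ be the event that, for all $j\ge0$, we have $\psi^{-J}w_{-j}\alpha\in U^-(T_0)$ and $w_{-j}^{-1}\psi^J\hat\calK$ is unsplit. Appending $J$ steps equal to $\psi$ turns a past in $E_J$ into a past in $E$. So it suffices to choose $u$ with $\PP(E_J)\to1$.

Almost surely $B=\sup_{j\geq0}(w_{-j}\alpha|F^+)$ is finite. So the first condition in $E_J$ holds for all large $J$. If $T$ is large compared with $B$ and $x\in U^+(T)$, then changing the base point of the Gromov product gives
\[
(w_{-j}^{-1}x\,|\,w_{-j}^{-1}F^+)\ge d_\calC(\alpha,w_{-j}\alpha)+T-2B-O(1).
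\]
By linear progress it follows that, almost surely,
\begin{equation}\label{eq:small}
\sup_{j\ge0}\ \sup_{x\in U^+(T)}(j+1)^2\varrho(w_{-j}^{-1}x,w_{-j}^{-1}F^+)\longrightarrow0\qquad(T\to\infty).
\end{equation}
Put $v_j=\varrho(w_{-j}^{-1}F^+,F^+)$. The set of $u$ with $|v_j-u|<\eps(j+1)^{-2}$ for some $j$ has Lebesgue measure $O(\eps)$. By Fubini's theorem, we can fix $u\in(u_0,2u_0)$ such that $\inf_j(j+1)^2|v_j-u|>0$ almost surely. Then \eqref{eq:small} shows that all the sets $w_{-j}^{-1}U^+(T)$ are unsplit once $T$ is large. Finally, $\psi^J\hat\calK\subset U^+(T)$ for all large $J$.
\end{proof}

Let $\Sigma_0=\{a\in G: a\hat\calK\subset\calK,\ a^{-1}\alpha\in U^-(T_0)\}$. This set contains $\psi$, and it lies in $\Sigma$ by \eqref{eq:inSigma}. Starting from $t_0'=1$, define stopping times
\[
t_k=\min\{n\ge t'_{k-1}:w_n\in\Sigma_0\},\qquad
t'_k=\min\{n>t_k:w_{t_k}^{-1}w_n\alpha\notin\calK\}.
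\]
Thus $t_k$ is an attempt to regenerate, and $t_k'$ is the time at which that attempt fails. If there is $k$ with $t_k<\infty=t_k'$, put $\tau=t_k$. Otherwise put $\tau=\infty$. Call a time $n$ \emph{good} if $\sigma^n\omega\in D\cap E$. By the ergodic theorem, good times have positive density.

\begin{claim}\label{claim:good}
If $\omega\in D$ and $n\ge1$ is good, then $\tau\le n$.
\end{claim}

\begin{proof}
Since $n$ is good, $w_n^{-1}\alpha\in U^-(T_0)$ and $w_m^{-1}w_n\hat\calK$ is unsplit for every $m<n$. The set $w_n\hat\calK$ meets $\calK$ at $w_n\alpha$, so it lies in $\calK$. Hence $w_n\in\Sigma_0$.

Let $k$ be the largest index with $t_k\le n$. Then $t_k'>n$, since otherwise $t_{k+1}\le n$. If $t_k=n$, then $t_k'=\infty$ because $\sigma^n\omega\in D$. If $t_k<n$, then $w_{t_k}^{-1}w_n\alpha\in\calK$, and so $w_{t_k}^{-1}w_n\hat\calK\subset\calK$. Since $\sigma^n\omega\in D$, we again get $t_k'=\infty$.
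\end{proof}

In particular $\tau<\infty$ almost surely on $D$. Let $H_n$ be the event that $n$ is one of the $t_k$ and $w_j\alpha\in\calK$ for $1\le j\le n$. It depends only on $s_1,\dots,s_n$. On $H_n$ we have $w_n\calK\subset\calK$, so
\[
D\cap\{\tau=n\}=H_n\cap\sigma^{-n}D .
\]
Thus, under $\QQ$, the steps after $\tau$ are independent of $(s_1,\dots,s_\tau)$ and again have the law given by $\QQ$. Setting $\tau_{k+1}=\tau_k+\tau(\sigma^{\tau_k}\omega)$ proves (1). Item (2) holds because $\Sigma_0\subset\Sigma$ and $\calK\subset P_0^+$.

Apply Claim \ref{claim:good} to $\sigma^{\tau_k}\omega$. If $n$ is good and $\tau_k<n$, then $\tau_{k+1}\le n$. Hence every good $n\geq1$ is a regeneration time, and $\tau_k=O(k)$ almost surely. It follows that
\[
\sum_{j\le k}|w_{\tau_{j-1}}^{-1}w_{\tau_j}|\le\sum_{n\le\tau_k}|s_n|=O(k).
\]
Averages of independent copies of a nonnegative variable with infinite mean are unbounded. This proves (3).

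For (4), suppose that the semigroup preserves a finite union $L$ of proper nonzero subspaces. The union $L'$ of their annihilators is then invariant under the adjoints. Each of the subspaces is preserved by a power of any given $A_a$ in the semigroup, so it contains the attracting line or lies in the repelling hyperplane. Hence
\begin{equation}\label{eq:dichotomy}
\xi_a\in L\quad\text{or}\quad\eta_a\in L'
\end{equation}
for every $a$ in the semigroup generated by $\supp\theta$.

We have $\psi\in\supp\theta$, because $t_1=1$ when $s_1=\psi$. By full support, the events $\xi^+\in P^+\setminus L$ and $\xi^-\in P^-\setminus L'$ have positive probability. For large $J$, so do their intersections with $D_J$ and $E_J$ respectively. Now insert $J$ steps equal to $\psi$, as in Claim \ref{claim:positive}. We find that $D\cap\{\xi^+\notin L\}$ has positive probability, and so does $E\cap\{\xi^-\in K\}$ for some compact $K\subset P^-\setminus L'$.

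Take a typical $\omega$ in both events. By the ergodic theorem, there are infinitely many good $n$ with $w_n^{-1}\xi^-\in K$. For these $n$, the element $a=w_n$ lies in the semigroup. We have $\xi^+\in aP^+$ and $a^{-1}\xi^-\in a^{-1}P^-\cap K$. By Lemma \ref{lem:linear}(4), $\xi_a$ tends to $\xi^+$ and $\eta_a$ approaches $K$. This contradicts \eqref{eq:dichotomy}.
\end{proof}

\section{The dimension of the generic directions}

We now prove Theorem \ref{thm:dim}. We will use the following consequence of the Besicovitch differentiation theorem: if $\rho'\ll\nu$, then $\rho'$ and $\nu$ have the same local dimensions $\rho'$-almost everywhere.

\subsection{Exact dimension and the lower bound}

We need the following case of the theorem of Ledrappier--Lessa \cite{LL}.

\begin{thm}[Ledrappier--Lessa]\label{thm:LL}
Let $\theta$ be a countably supported probability measure on $\mathrm{SL}(N,\RR)$ with finite entropy and $\int\log\|A\|\,d\theta<\infty$. If $\theta$ has a unique stationary probability measure on $\PP(\RR^N)$, then that measure is exact dimensional.
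\end{thm}

Apply this to the image of our measure $\theta$ under $a\mapsto A_a$. The moment and entropy are finite by Proposition \ref{prop:regen}(3), Lemma \ref{lem:linear}(1) and \eqref{eq:growth}. Strong irreducibility and proximality imply that the stationary measure is unique \cite[Chapter III]{BL}. So $\rho$ is exact dimensional.

Hence the local dimension of $\nu$ exists and is constant on a set of positive measure. The group $G$ acts by bi-Lipschitz maps and preserves the class of $\nu$, so the local dimensions of $\nu$ are $G$-invariant almost everywhere. By ergodicity, $\nu$ is exact dimensional. Since $\calG_\mu$ has full measure, $\dim\nu\le\dim_H\calG_\mu$.

For the lower bound, fix a small $\eps>0$. Choose $n_0$ and a set $\Omega'\subset D$ of positive probability on which, for all $n\ge n_0$,
\[
\mu^{*n}(w_n)\le e^{-(h-\eps)n},\qquad\big||w_n|-\ell n\big|\le\eps n,
\]
and $[n,(1+\eps)n]$ contains a regeneration time. Let $\rho'\le\nu$ be the image of $\PP|_{\Omega'}$ under $\xi^+$.

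Let $n\ge n_0$ be a regeneration time of $\omega\in\Omega'$. By Lemma \ref{lem:linear}(2), the ball $B$ of radius $ce^{-2(\ell+\eps)n}$ about $\xi^+(\omega)$ lies in $w_nP^+$. Any path $(w_k')$ in $\Omega'$ whose limit lies in $B$ has a regeneration time $n'\in[n,(1+\eps)n]$. Lemma \ref{lem:linear}(3) gives $|w_n^{-1}w'_{n'}|\le C\eps n+C$. Summing over the possible $n'$ and $w'_{n'}$ with \eqref{eq:growth}, we obtain
\[
\rho'(B)\le Cn\,e^{C\eps n}e^{-(h-\eps)n}.
\]
So $\dim\nu\ge(h-C\eps)/(2\ell+2\eps)$, and letting $\eps\to0$ gives $\dim\nu\ge h/2\ell$.

\subsection{The upper bound}

We first count the positions of all normal sequences, in the manner of Bowen \cite{Bow}.

\begin{lem}\label{lem:count}
For each $\eps>0$ there are sets $W_n\subset G$ of size $O(e^{(h+C\eps)n})$, with $C$ independent of $\eps$, with the following property. For any normal sequence and all large $n$, the set $W_n$ contains every $a$ with $|w_n^{-1}a|\le\eps n$.
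\end{lem}

\begin{proof}
Choose $L$ so that the entropy $H(\mu^{*L})$ satisfies $H(\mu^{*L})+\log2<(h+\eps)L$. Let $p$ be the average of $\mu^{*L}$ and the probability measure proportional to $e^{-(N+1)|a|}$. Then $-\log p(a)=O(1+|a|)$. So for a normal sequence
\[
-\frac1n\sum_{k=0}^{n-L}\log p(w_k^{-1}w_{k+L})\longrightarrow-\sum_a\mu^{*L}(a)\log p(a)<(h+\eps)L .
\]
For large $n$, some residue class of $k$ modulo $L$ therefore contributes at most $(h+\eps)n$ to the sum. Normality also gives $|s_n|=o(n)$. Thus $w_n=bvb'$, where $|b|,|b'|\le\eps n$ and $p^{*k}(v)\ge e^{-(h+\eps)n}$ for some $1\le k\le n$. There are at most $ne^{(h+\eps)n}$ such $v$. Let $W_n$ consist of the products $bvb'$ with $v$ of this kind and $|b|,|b'|\le2\eps n$, and apply \eqref{eq:growth}.
\end{proof}

Consider the open box $\{\phi_tq(\eta,\xi):\eta\in P_0^-,\ \xi\in P_0^+,\ |t|<1\}$. The laws of $\xi^\pm$ have full support, so by Proposition \ref{prop:measure} its image in $\calQ$ has positive measure. By Theorem \ref{thm:char}, every generic ray enters this image at arbitrarily large times. Genericity is preserved by $G$ and by shifting time. So it suffices to bound the dimension of the set of $\xi\in P_0^+$ for which the ray of $q(\eta,\xi)$ is generic for some $\eta\in P_0^-$.

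A return of such a ray at a large time $t$ gives an element $a$ with $(a^{-1}\eta,a^{-1}\xi)\in P_0^-\times P_0^+$, such that $ao$ is within $O(1)$ of the position of the ray at time $t$. Lemma \ref{lem:align}, with $x=a^{-1}\xi$ and $y=\eta$, shows that $a\in\Sigma$. Put $n=\lfloor t/\ell\rfloor$. By tracking and Lemma \ref{lem:count}, we obtain for infinitely many $n$ an element $a$ with
\[
\xi\in aP^+,\qquad a\in\Sigma\cap W_n,\qquad\big||a|-\ell n\big|\le\eps n .
\]

A convex set in $\RR^{N-1}$ which has volume $v$ and contains a ball of radius $r$ can be covered by $O(vr^{-(N-1)})$ balls of radius $r$, because its $r$-neighborhood lies in a dilate by a factor of two. By Lemma \ref{lem:linear}(2), $aP^+$ is covered by $O(e^{(N-2)|a|})$ balls of radius $e^{-2|a|}$. For $0\leq \delta\le N$, the sum of the $\delta$th powers of all the radii at stage $n$ is at most
\[
C\exp\big((h+(N-2-2\delta)\ell+C\eps)n\big).
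\]
If $2\delta>N-2+h/\ell$ and $\eps$ is small, this is summable in $n$. Hence $\dim_H\calG_\mu\le h/2\ell+3g-4$.

\subsection{The case of equality}

\begin{prop}\label{prop:ac}
If $h=N\ell$, then $\nu$ is not singular to Lebesgue measure.
\end{prop}

\begin{proof}
Let $\Phi(a)$ be the probability that the walk ever visits $a$. Then $\Phi(ab)\ge\Phi(a)\Phi(b)$. The walk is transient, so $\sum_n\mu^{*n}(a)\le C\Phi(a)$. By Blach\`ere--Ha\"issinsky--Mathieu \cite{BHM08}, every transient walk with finite entropy satisfies $-\frac1n\log\Phi(w_n)\to h$ almost surely.

By Lemma \ref{lem:linear}(1), for a suitable constant $C_1\geq 0$ the function
\[
Z(a)=\log\Phi(a)+N|a|-C_1
\]
satisfies $Z(ab)\ge Z(a)+Z(b)$ on $\Sigma$. We work under $\QQ$. Since $h=N\ell$, almost surely $Z(w_{\tau_k})=o(k)$. On the other hand, $Z(w_{\tau_{jk}})$ is at least a sum of $j$ independent copies of $Z(w_{\tau_k})$, whose positive part is integrable. The law of large numbers gives $\EE Z(w_{\tau_k})\le0$ for every $k$.

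Let $X$ be a random element with law $p_K=\frac1K\sum_{k=K+1}^{2K}\theta^{*k}$. With constants independent of $K$,
\[
\EE Z(X)\le0,\qquad\EE|X|\le CK,\qquad p_K(a)\le\frac{\sum_n\mu^{*n}(a)}{K\,\PP(D)}\le\frac{C\Phi(a)}{K}.
\]
The last inequality and \eqref{eq:growth} give
\[
\EE\,e^{-Z(X)-|X|/K}\le\frac CK\sum_ae^{-(N+1/K)|a|}\le C .
\]
Since $-Z(X)\le e^{-Z(X)-|X|/K}+|X|/K$, the negative part of $Z(X)$ has bounded mean. Hence so does its positive part. By Markov's inequality, there is $C_2$ such that
\[
B_K=\{a\in\supp p_K: Z(a)\le C_2,\ |a|\le C_2K\}
\]
has $p_K$-measure at least $1/2$. On this set, $p_K(a)\le Ce^{-N|a|}/K$.

Let $\mathrm{vol}$ be normalized Lebesgue measure on $P^+$, and compare
\[
\chi_K=\sum_{a\in B_K}p_K(a)\,a\rho\qquad\text{and}\qquad\chi_K'=\sum_{a\in B_K}p_K(a)\,a\mathrm{vol}.
\]
Stationarity gives $\chi_K\le\rho$. By Lemma \ref{lem:linear}(2) and (3), the density of $\chi_K'$ at $\xi$ is at most
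\[
\frac CK\,\#\{a\in B_K:\xi\in aP^+\}\le C .
\]
The two measures have the same mass, which is at least $1/2$. They have the same weak limits, because the sets $aP^+$ with $a\in B_K$ have diameter $O(e^{-cK})$. Any such limit is a nonzero measure dominated both by $\rho$ and by $C\,\mathrm{vol}$. Since $\rho\ll\nu$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dim}]
Only the equivalences remain. The inequalities already proved, together with $h\le N\ell$, give (a)$\Rightarrow$(b)$\Rightarrow$(c). Both $\nu$ and Lebesgue measure are quasi-invariant and ergodic, the latter by Masur \cite{Mas82}. So they are either equivalent or singular, and Proposition \ref{prop:ac} gives (c)$\Rightarrow$(d). Clearly (d)$\Rightarrow$(a).

The Masur--Veech measure is ergodic, and its vertical foliations are distributed in the Lebesgue class \cite{Mas82,Vee}. For $\nu$-almost every $\xi$, every ray with vertical foliation $\xi$ is generic, since it stays a bounded distance from the ray based at $o$. So if (d) holds, Masur--Veech almost every ray equidistributes to $m_\mu$, which gives (e). Conversely, if (e) holds, Proposition \ref{prop:measure} shows that $\nu$ and Lebesgue measure have the same $G$-invariant null sets. This gives (d).
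\end{proof}

\begin{thebibliography}{BHM11}

\bibitem[ABEM]{ABEM} J. Athreya, A. Bufetov, A. Eskin, and M. Mirzakhani, \emph{Lattice point asymptotics and volume growth on Teichm\"uller space}, Duke Math. J. 161 (2012).

\bibitem[BHM08]{BHM08} S. Blach\`ere, P. Ha\"issinsky, and P. Mathieu, \emph{Asymptotic entropy and Green speed for random walks on countable groups}, Ann. Probab. 36 (2008).

\bibitem[BHM11]{BHM11} S. Blach\`ere, P. Ha\"issinsky, and P. Mathieu, \emph{Harmonic measures versus quasiconformal measures for hyperbolic groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011).

\bibitem[BL]{BL} P. Bougerol and J. Lacroix, \emph{Products of random matrices with applications to Schr\"odinger operators}, Birkh\"auser, 1985.

\bibitem[Bow]{Bow} R. Bowen, \emph{Topological entropy for noncompact sets}, Trans. Amer. Math. Soc. 184 (1973).

\bibitem[DWZ]{DWZ} M. G. Durham, C. Wu, and K. Zhu, \emph{Atypical generic directions in Teichm\"uller space}, arXiv:2504.17986.

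\bibitem[DY]{DY} M. Dussaule and W. Yang, \emph{The Hausdorff dimension of the harmonic measure for relatively hyperbolic groups}, Trans. Amer. Math. Soc. Ser. B 10 (2023).

\bibitem[ER]{ER} A. Eskin and K. Rafi, \emph{Thurston measure is stationary with exponential Teichm\"uller moment}, arXiv:2611.26798.

\bibitem[Gad]{Gad} V. Gadre, \emph{Harmonic measures for distributions with finite support on the mapping class group are singular}, Duke Math. J. 163 (2014).

\bibitem[GMT]{GMT} V. Gadre, J. Maher, and G. Tiozzo, \emph{Word length statistics for Teichm\"uller geodesics and singularity of harmonic measure}, Comment. Math. Helv. 92 (2017).

\bibitem[GM]{GM} F. Gardiner and H. Masur, \emph{Extremal length geometry of Teichm\"uller space}, Complex Variables Theory Appl. 16 (1991).

\bibitem[GQR]{GQR} I. Gekhtman, Y. Qing, and K. Rafi, \emph{Genericity of sublinearly Morse directions in CAT(0) spaces and the Teichm\"uller space}, preprint, 2022.

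\bibitem[GT]{GT} I. Gekhtman and G. Tiozzo, \emph{Entropy and drift for Gibbs measures on geometrically finite manifolds}, Trans. Amer. Math. Soc. 373 (2020).

\bibitem[Gou]{Gou} S. Gou\"ezel, \emph{Exponential bounds for random walks on hyperbolic spaces without moment conditions}, Tunis. J. Math. 4 (2022).

\bibitem[GMM]{GMM} S. Gou\"ezel, F. Math\'eus, and F. Maucourant, \emph{Entropy and drift in word hyperbolic groups}, Invent. Math. 211 (2018).

\bibitem[HMM]{HMM} P. Ha\"issinsky, P. Mathieu, and S. M\"uller, \emph{Renewal theory for random walks on surface groups}, Ergodic Theory Dynam. Systems 38 (2018).

\bibitem[Kai]{Kai} V. Kaimanovich, \emph{Ergodicity of harmonic invariant measures for the geodesic flow on hyperbolic spaces}, J. Reine Angew. Math. 455 (1994).

\bibitem[KM]{KM} V. Kaimanovich and H. Masur, \emph{The Poisson boundary of the mapping class group}, Invent. Math. 125 (1996).

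\bibitem[KV]{KV} V. Kaimanovich and A. Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. 11 (1983).

\bibitem[Kar]{Kar} A. Karlsson, \emph{Two extensions of Thurston's spectral theorem for surface diffeomorphisms}, Bull. Lond. Math. Soc. 46 (2014).

\bibitem[Kla]{Kla} E. Klarreich, \emph{The boundary at infinity of the curve complex and the relative Teichm\"uller space}, Groups Geom. Dyn. 16 (2022).

\bibitem[LL]{LL} F. Ledrappier and P. Lessa, \emph{Exact dimension of Furstenberg measures}, Geom. Funct. Anal. 33 (2023).

\bibitem[MT]{MT} J. Maher and G. Tiozzo, \emph{Random walks on weakly hyperbolic groups}, J. Reine Angew. Math. 742 (2018).

\bibitem[Mas80]{Mas80} H. Masur, \emph{Uniquely ergodic quadratic differentials}, Comment. Math. Helv. 55 (1980).

\bibitem[Mas82]{Mas82} H. Masur, \emph{Interval exchange transformations and measured foliations}, Ann. of Math. 115 (1982).

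\bibitem[MM]{MM} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves II: hierarchical structure}, Geom. Funct. Anal. 10 (2000).

\bibitem[MS]{MS} H. Masur and J. Smillie, \emph{Quadratic differentials with prescribed singularities and pseudo-Anosov diffeomorphisms}, Comment. Math. Helv. 68 (1993).

\bibitem[PH]{PH} R. Penner with J. Harer, \emph{Combinatorics of train tracks}, Ann. of Math. Stud. 125, Princeton, 1992.

\bibitem[Raf]{Raf} K. Rafi, \emph{Hyperbolicity in Teichm\"uller space}, Geom. Topol. 18 (2014).

\bibitem[Rap]{Rap} A. Rapaport, \emph{Exact dimensionality and Ledrappier--Young formula for the Furstenberg measure}, Trans. Amer. Math. Soc. 374 (2021).

\bibitem[SZ]{SZ} A.-S. Sznitman and M. Zerner, \emph{A law of large numbers for random walks in random environment}, Ann. Probab. 27 (1999).

\bibitem[Tan]{Tan} R. Tanaka, \emph{Dimension of harmonic measures in hyperbolic spaces}, Ergodic Theory Dynam. Systems 39 (2019).

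\bibitem[Tio]{Tio} G. Tiozzo, \emph{Sublinear deviation between geodesics and sample paths}, Duke Math. J. 164 (2015).

\bibitem[V\"ai]{Vai} J. V\"ais\"al\"a, \emph{Gromov hyperbolic spaces}, Expo. Math. 23 (2005).

\bibitem[Vee]{Vee} W. Veech, \emph{The Teichm\"uller geodesic flow}, Ann. of Math. 124 (1986).

\end{thebibliography}

\end{document}
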